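\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[authoryear]{natbib}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\G}{\mathbb G}
\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\U}{\mathcal U}
\newcommand{\J}{\mathcal J}
\newcommand{\Or}{\mathsf O}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
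\newcommand{\vol}{\operatorname{vol}}

\begin{document}
\title{Local Universality in Multivariate Random Moment Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study uniformly distributed moment sequences in $d$ variables, on spheres, balls, simplices, cubes and arbitrary closed manifolds, with finitely many moments possibly fixed by a constraint. At the finest scale that its moments resolve, such a sequence is shown to converge to a stationary random field on $\R^d$. Up to an explicit factor coming from the constraint, the limit depends only on the shape of the set of frequencies. In particular, it is the same for all manifolds of a given dimension. For $d=1$ it is given by the $\mathrm{Sine}_4$ process of random matrix theory with Gamma weights. We also prove that almost all moments are asymptotically Gaussian with a universal variance profile, and we determine the volume of moment spaces and their sections on the exponential scale in terms of a universal constant. The proofs replace canonical moments by a transport inequality for the moment cone.
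\end{abstract}
\maketitle

\section{Introduction}

The truncated moment problem asks which finite sequences are moments of a probability measure on a given set $E$. For compact $E$ these sequences form a convex body, the moment space, whose geometry has been studied since \cite{KS}. The random moment problem asks what a typical point of this body looks like when the number of moments is large.

For $E=[0,1]$ much is known. \cite{CKS} showed that the first few coordinates of a uniformly distributed point converge to the moments of the arcsine law, with Gaussian fluctuations. Large deviations are due to \cite{GL}, and unbounded intervals and non-uniform distributions were treated by \cite{DN} and \cite{DTVa}. Our starting point is the paper of \cite{DTVb}, where finitely many moments are fixed. There the limit becomes a Bernstein-Szeg\H o measure. It minimizes a Kullback-Leibler divergence instead of a logarithmic energy, so that the constraint breaks the link with random matrices on the macroscopic scale.

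All these works rest on canonical moments or recurrence coefficients. These are independent under the uniform distribution and identify the problem with a $\beta$-ensemble for $\beta=4$, see \cite{KN}. In several variables no such coordinates and no such matrix model are known. Estimates for the volume of moment spaces exist, see \cite{Ble}, but they concern fixed degree and growing dimension.

A recurring theme of the subject is universality. In random matrix theory the strongest form of universality is local: the global density of eigenvalues depends on the model, while the microscopic limit does not, see \cite{BEY}. In higher dimension, already the existence of a microscopic limit is a delicate matter for strongly correlated systems, since phase transitions have to be excluded. For the planar Coulomb gas, \cite{BL} obtain it in a fluid regime.

In this paper we prove local universality for the random moment problem in every dimension, with or without constraints. The limit is a higher-dimensional relative of the $\mathrm{Sine}_4$ process. It also governs the joint law of almost all moments, and the volume of the moment space. To our knowledge these results are new for $d\geq2$.

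We now describe the setting. Let $\Omega\subset\R^d$ be an origin-symmetric convex body of volume $(2\pi)^d$, called the \emph{band}, and let $\Or$ be the group of orthogonal maps preserving $\Omega$.

\begin{defn}[Model]
A \emph{model} with band $\Omega$ is a space $E=M/\Gamma$ with its normalized volume $\sigma$, together with a real orthonormal basis $e_0=1,e_1,\dots$ of $L^2(\sigma)$ with frequencies $\xi_j\in\R^d$, of one of the following two types.
\begin{enumerate}
\item[(A)] $\Omega$ is a ball, $M$ is a closed connected Riemannian manifold of dimension $d$, $\Gamma$ is a finite group of isometries, and $-\Delta e_j=|\xi_j|^2e_j$.
\item[(B)] $M=\R^d/2\pi\mathbb Z^d$, and $\Gamma\subset\Or$ is trivial or the group of all coordinate sign changes. Accordingly, the $e_j$ are the normalized sines and cosines, or products of cosines, with frequencies $\xi_j\in\mathbb Z^d$.
\end{enumerate}
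\end{defn}

We order the basis so that for every real $n>0$ the functions with $\xi_j\in n\Omega$ are $e_0,\dots,e_{N-1}$, where $N=N(n)$. Their span is denoted by $V_n$. With $m_j(\mu):=\int e_j\,d\mu$, the $n$-th moment space is
\[
\M_n(E):=\{(m_1(\mu),\dots,m_{N-1}(\mu)) : \mu\text{ is a probability measure on }E\}.
\]
The uniform distribution is preserved by a change of basis of $V_n$. Hence the usual power moment problems are included. For $M=S^d$ and trivial $\Gamma$, the space $V_n$ consists of all polynomials up to some degree, which is asymptotically proportional to $n$. Dividing by the reflection in one coordinate gives the polynomials on the ball. Dividing by all coordinate reflections and squaring the coordinates gives those on the simplex. In case (B), the substitution $x_i=(1+\cos\theta_i)/2$ gives the polynomials on $[0,1]^d$, graded by total degree if $\Omega$ is a cross-polytope and by maximal degree if $\Omega$ is a cube. For $d=1$ this is the Hausdorff moment problem, and $\sigma$ is the arcsine law.

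\begin{defn}[Admissible Constraint]
A \emph{constraint} $\C$ consists of $k\geq0$ equations $\int f_i\,d\mu=c_i$, where $f_1,\dots,f_k\in\bigcup_nV_n$ and $1,f_1,\dots,f_k$ are linearly independent. Let $\F$ be the span of these functions, and let $c$ be the linear functional on $\F$ with $c(1)=1$ and $c(f_i)=c_i$. The constraint is \emph{admissible} if $c(p)>0$ for all nonzero $p\geq0$ in $\F$.
\end{defn}

For an admissible constraint and large $n$, the moment sequences satisfying $\C$ form a section $\M_n^\C(E)$ of dimension $N-1-k$. The case $k=0$ is the whole moment space.

The paper is organized as follows. Section \ref{sec_results} contains the results. In Section \ref{sec_param} we represent a random moment sequence by a measure with independent weights. Section \ref{sec_transport} proves the transport inequality, and Section \ref{sec_blocks} uses it to compare different models. Constraints are treated in Section \ref{sec_constraints}, and the proofs are completed in Section \ref{sec_proofs}.

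\section{Uniformly distributed random moment sequences}\label{sec_results}

Throughout, $\C$ is admissible, $(m_1^{(n)},\dots,m_{N-1}^{(n)})$ is uniformly distributed on $\M_n^\C(E)$, and $m_0^{(n)}:=1$. The constraint enters our results only through the unique minimizer $S$ of
\begin{equation}\label{dual}
p\mapsto c(p)-\int\log p\,d\sigma,\qquad p\in\F,\ p\geq0 .
\end{equation}
Without constraints $S=1$. We recall in Section \ref{sec_constraints} that, among the measures $\mu$ satisfying $\C$, the Kullback-Leibler divergence $H(\sigma|\mu)$ is minimized by $\sigma/S$ plus a measure carried by $\{S=0\}$, and that the minimum is $\int\log S\,d\sigma$. On an interval, $\sigma/S$ is the Bernstein-Szeg\H o measure of \cite{DTVb}. Since $S$ is smooth and $1/S$ is integrable, we always have $S>0$ if $d\leq2$. In higher dimension this can fail. For example, on $S^3$ the constraint $\int x_1\,d\mu=c_1\in(\frac12,1)$ gives $S=(1-x_1)/(1-c_1)$ and an atom of mass $2c_1-1$ at the pole.

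A \emph{multiplier} is a real $\Or$-invariant function $\psi\in C_c^\infty(\R^d)$. It is a \emph{window} if its support lies in the interior of $\Omega$. We write $\check\psi(v)=(2\pi)^{-d}\int\psi(\xi)e^{i\xi\cdot v}d\xi$. Fix linear isometries $\tau_x:\R^d\to T_xE$ that depend continuously on $x$ outside a closed null set, with $\tau_x\in\Or$ in case (B). For a window $\psi$ put
\[
F_n:=\sum_{j<N}\psi(\xi_j/n)\,m_j^{(n)}e_j,\qquad F_{n,x}(v):=F_n\big(\exp_x(\tau_xv/n)\big),\quad v\in\R^d .
\]
Thus $F_n$ is what the moments reveal about a representing measure, and $F_{n,x}$ is its blow-up at $x$. A \emph{local observable} is a bounded Lipschitz function on $E\times C(B_r)$, where $B_r\subset\R^d$ is a closed ball. Our main result is the following.

\begin{thm}[Local Universality]\label{thm_local}
For every band $\Omega$ there is a stationary random measure $\Xi$ on $\R^d$ of intensity one with the following property. For every model with band $\Omega$, every admissible constraint, every window $\psi$, every local observable $G$ and every $\e>0$ there is $a>0$ such that for all large $n$
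\[
\P\left(\left|\int_EG\big(x,S(x)F_{n,x}\big)\,d\sigma(x)-\int_E\E\,G\big(x,\check\psi*\Xi\big)\,d\sigma(x)\right|>\e\right)\leq e^{-aN}.
\]
\end{thm}

The theorem determines the laws of the fields $\check\psi*\Xi$. The measure $\Xi$ itself need not be unique, just as a truncated moment sequence does not determine a measure. On the sphere and on the torus (with constant $\tau_x$), the law of $F_{n,x}$ in the unconstrained problem does not depend on $x$. This gives

\begin{cor}
On $S^d$ and on the torus, without constraints, $F_{n,x}\to\check\psi*\Xi$ in distribution in $C(\R^d)$ for every fixed $x$.
\end{cor}

Next we turn to the moments themselves. The central limit theorems quoted in the introduction concern a fixed number of initial moments in one variable. The next result describes almost all moments in any number of variables.

\begin{thm}[Central Limit Theorem]\label{thm_clt}
On the interior of $\Omega$, the spectral measure of $\Xi$ has an integrable density $\rho\geq1$. Suppose that $S>0$, and let $l\in\mathbb N$ and $\e>0$. Then there is a window $\varsigma\geq0$ with $\|\varsigma^2-\rho\|_{L^1(\Omega)}\leq\e$, and for all large $n$ a set $I_n$ of at least $(1-\e)N$ indices, such that the following holds. For all $j_1,\dots,j_l\in I_n$, the law of
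\[
\sqrt N\,\big(m^{(n)}_{j_1},\dots,m^{(n)}_{j_l}\big)
\]
is within bounded Lipschitz distance $\e$ of the centered normal law in which the coordinates with indices $i,j$ have covariance
\[
\varsigma(\xi_i/n)\,\varsigma(\xi_j/n)\int_E\frac{e_ie_j}{S^2}\,d\sigma .
\]
\end{thm}

Without constraints, typical moments are thus asymptotically independent Gaussians, and the variance at frequency $n\xi$ is $\rho(\xi)/N$. The window $\varsigma$ appears only because we do not know that $\rho$ is continuous.

\begin{thm}[Volume]\label{thm_vol}
For every band $\Omega$ there is $v_\Omega\in(0,\infty)$ such that for every model with band $\Omega$ and every admissible constraint
\[
\lim_{n\to\infty}\sqrt N\,\big(\vol_{N-1-k}\M_n^\C(E)\big)^{1/N}=v_\Omega\exp\Big(-\int_E\log S\,d\sigma\Big).
\]
\end{thm}

\begin{rem}\strut
\begin{enumerate}
\item In case (A) the objects $\check\psi*\Xi$, $\rho$ and $v_\Omega$ depend on the dimension alone. They are the same for the sphere, the ball, the simplex and every closed manifold.
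\item The exponential bound shows that the limit in Theorem \ref{thm_local} is shared by all distributions on $\M_n^\C(E)$ whose density with respect to the uniform one is at most $e^{o(N)}$.
\item If $\check\psi\geq0$ and $\psi\neq0$, the limit field is nonnegative and has positive variance. So it is not Gaussian, although almost all moments are.
\item For $d\geq2$ we have no formula for $\Xi$, $\rho$ or $v_\Omega$, and Theorem \ref{thm_clt} says nothing about any particular fixed index. Polynomials on general convex bodies are not covered. There the band should vary with the point, as the results of \cite{Huang} suggest.
\end{enumerate}
\end{rem}

\subsection{Connection to Random Matrix Theory}
For $d=1$ everything can be identified.

\begin{prop}\label{prop_sine}
Let $d=1$, so that $\Omega=[-\pi,\pi]$. Then one may take $\Xi=\sum_i\gamma_i\delta_{y_i}$, where $(y_i)$ is the $\mathrm{Sine}_4$ process of intensity $\frac12$ and the $\gamma_i$ are independent $\mathrm{Gamma}(2)$ variables, independent of $(y_i)$. Moreover $v_\Omega=\sqrt{2\pi e}$ and
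\[
\rho(\pi t)=1+|t|-\frac{|t|}2\log(1-|t|),\qquad |t|<1 .
\]
\end{prop}

So a constraint breaks the connection to random matrices globally but not locally, where it only multiplies the weights by $1/S(x)$. Gamma-weighted $\mathrm{Sine}_\beta$ processes also occur as spectral measures in \cite{VV}, and Gaussian limits for traces of circular ensembles are studied by \cite{Li}.

The proof for general $d$ follows a variational strategy known from log-gases. There, independent blocks are pasted together to compute the free energy \citep{LS}, and displacement convexity shows that the one-dimensional minimizer is unique \citep{EHL}. That argument uses the strict convexity of the interaction. Here the energy is linear, and all the structure lies in the boundary of the moment cone, which we cannot describe.

We proceed as follows. If a law has nearly maximal entropy, then the Brenier map onto it is nearly a translation. This part is standard, see \cite{CE}. The new step is to exclude translations. A random representing measure has holes with positive probability, and a map into the cone cannot remove mass from a hole. Hence the displacement is almost nonnegative, and since its mean is almost zero, it is small. The result is a bound of transport distance by relative entropy, in the spirit of \cite{Marton}.

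\section{Parametrization and Local Bounds}\label{sec_param}

From now on distances on $E$ are multiplied by $n$, and $dx$ denotes the measure $N\sigma$. By Weyl's law $N\sim n^d\vol(E)$, so $dx$ is the volume of the dilated metric up to a factor $1+o(1)$. Balls $B(x,r)$, gradients and $\exp_x$ refer to the dilated metric, and $\la\cdot,\cdot\ra$ and $\|\cdot\|_q$ refer to $dx$. We identify a function $f$ with the measure $f\,dx$. Constants $C$ may depend on the model, the constraint and the multipliers, but not on $n$.

Write $V=V_n$. For a signed measure $\mu$ and a multiplier $\psi$ put
\[
\Pi\mu:=\frac1N\sum_{j<N}m_j(\mu)e_j,\qquad T_\psi\mu:=\frac1N\sum_j\psi(\xi_j/n)m_j(\mu)e_j=\int K_\psi(\cdot,y)\,d\mu(y).
\]
Then $\Pi$ is the orthogonal projection onto $V$. We fix a multiplier $\chi$ equal to $1$ on $\Omega$, so that $\Pi=\Pi T_\chi=T_\chi\Pi$. If $\Gamma$ is trivial, then for every $b>0$
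\begin{gather}
|K_\psi(x,y)|+|\nabla_xK_\psi(x,y)|\leq C_b(1+\dist(x,y))^{-b},\label{decay}\\
K_\psi(x,\exp_x\tau_xv)\to\check\psi(v)\quad\text{uniformly in $x$ and in bounded $v$.}\label{conv}
\end{gather}
In case (B) this is Poisson summation. In case (A) it follows from the fact that $f(-n^{-2}\Delta)$, $f\in C_c^\infty(\R)$, is a semiclassical pseudodifferential operator with principal symbol $f(|\xi|^2)$, see \cite[Proposition 2.1]{BGT}. For general $\Gamma$ the kernel is obtained by summing over $\Gamma$. So \eqref{decay} persists, and \eqref{conv} holds when the distance from $x$ to the singular set of $E$ tends to infinity. We shall use the following direct consequences.
\begin{enumerate}
\item[(K1)] $N^{-1}\tr(gT_\psi)\to\check\psi(0)\int g\,d\sigma$ for $g\in C(E)$. In particular, for $\delta>0$ and large $n$, at most $C\delta N$ frequencies lie in $n\Omega\setminus(1-\delta)n\Omega$.
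\item[(K2)] For $v\in V$ and $q\in\{1,2\}$ we have $\int\sup_{B(x,r)}(|v|+|\nabla v|)^q\,dx\leq C_r\|v\|_q^q$. Here one uses $v=T_\chi v$.
\item[(K3)] If $\check\psi\geq0$, then $\sup_y\int K_\psi(x,y)_-\,dx\to0$. This holds on $M$ and survives summation over $\Gamma$.
\item[(K4)] For a fixed Lipschitz function $g$ on $E$, the kernel of the commutator $[T_\psi,g]$ is bounded by $C_bn^{-1}(1+\dist)^{-b}$.
\end{enumerate}

Let $\K:=\{\Pi\mu:\mu\geq0\}\subset V$ be the moment cone. For strictly positive $p\in V$ define
\[
Z(p):=\int_\K e^{-\la L,p\ra}dL,\qquad d\G_p(L):=Z(p)^{-1}e^{-\la L,p\ra}1_\K(L)\,dL,\qquad\G:=\G_1 .
\]
Under $\G_p$ the variable $\la L,p\ra$ has the $\mathrm{Gamma}(N)$ distribution. Hence the differential entropy is $h(\G_p)=\log Z(p)+N$, and for a law $\nu$ on $\K$
\begin{equation}\label{gibbs}
0\leq H(\nu|\G)=h(\G)-h(\nu)+\E_\nu\la L,1\ra-N .
\end{equation}

Our substitute for canonical moments comes from a triangulation. Triangulations are used in a similar way by \cite{Sar} to study volumes of convex hulls.

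\begin{lemma}\label{lem_param}
There are random points $x_1,\dots,x_N\in E$ and independent standard exponential variables $w_1,\dots,w_N$, independent of the points, such that $\mu:=\sum_iw_i\delta_{x_i}$ satisfies $\Pi\mu\sim\G$. For strictly positive $p\in V$ we have $Z(p)/Z(1)=\E\prod_ip(x_i)^{-1}$. If $\P_p$ denotes the law with density proportional to $\prod_ip(x_i)^{-1}$, then $\Pi(\mu/p)\sim\G_p$ under $\P_p$.
\end{lemma}
\begin{proof}
Take increasing finite subsets of $E$ with dense union. The cones generated by the corresponding vectors $\Pi\delta_x$ exhaust the interior of $\K$. Divide each of them into simplicial cones generated by $N$ of these vectors. Conditioned on a simplicial cone, $\G$ is the law of $\sum_iw_i\Pi\delta_{x_i}$, because $\la\Pi\delta_x,1\ra=1$. Choosing the simplicial cone with its conditional probability gives a law on $E^N$, and any weak limit point of these laws has the first property. The other two follow on multiplying by $\exp(-\sum_iw_i(p(x_i)-1))$ and substituting $w_i/p(x_i)$ for $w_i$.
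\end{proof}

A random measure $\mu$ is called \emph{tame} if $\E\mu(B(x,1))^4$ is bounded uniformly in $x$ and $n$. By \eqref{decay}, a tame measure satisfies $\E|T_\psi\mu(x)|^4\leq C$ and $\E\|\Pi\mu\|_2^2\leq\E\|T_\chi\mu\|_2^2\leq CN$.

\begin{lemma}\label{lem_mass}
There are $r_0>0$ and functions $\beta_x$, $x\in E$, with $|\beta_x|\leq C(1+\dist(\cdot,x))^{-d-2}$ and $\int\beta_x\geq\frac12$, such that for every measure $\mu\geq0$ and every $t>0$
\[
\mu(B(x,r_0))\geq t\quad\Longrightarrow\quad\Pi\mu\in t\,\Pi\beta_x+\K .
\]
Consequently, if $p\in\bigcup_nV_n$ is strictly positive, $n$ is large and $\Pi\mu\sim\G_p$, then
\begin{equation}\label{tail}
\P\big(\mu(B(x,r_0))\geq t\big)\leq e^{-tp(x)/3}.
\end{equation}
In particular, the measure of Lemma \ref{lem_param} is tame.
\end{lemma}
\begin{proof}
By \eqref{decay} there is $C_1$ such that for $r_0\leq1$ and $y\in B(x,r_0)$
\[
K_\chi(\cdot,y)\geq\beta_x:=K_\chi(\cdot,x)-C_1r_0(1+\dist(\cdot,x))^{-d-2}.
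\]
Since $K_\chi(\cdot,x)$ has integral $1$, we get $\int\beta_x\geq\frac12$ for small $r_0$. Applying $\Pi$ to the inequality gives $\Pi\delta_y\in\Pi\beta_x+\K$, and integration over $y$ proves the implication. By a translation, $\G_p(t\Pi\beta_x+\K)\leq\exp(-t\la\beta_x,p\ra)$. Finally, $\la\beta_x,p\ra=p(x)\int\beta_x+O(1/n)$.
\end{proof}

The next lemma replaces Gaussian noise by noise that does not leave the cone. We write $W$ for a standard Gaussian vector in $V$.

\begin{lemma}\label{lem_noise}
There are a random function $U$ with $0\leq U\leq1$ and a finite function $\omega$, independent of $n$ and with $\omega(0+)=0$, such that for all $\theta,\eta>0$ and every square integrable random $L\in V$ independent of $U$ and $W$
\[
h(L+\theta\,\Pi U)\geq h(L+\sqrt\eta\,W)-\omega(\sqrt\eta/\theta)N .
\]
\end{lemma}
\begin{proof}
Partition $E$ into cells $D_1,\dots,D_J$ of small fixed diameter and of measure bounded below, so that $J\leq CN$. By (K2), replacing $v\in V$ by its cell averages changes it by at most $\frac12\|v\|_2$. Hence the map $A\zeta:=\Pi\sum_j\zeta_j1_{D_j}$ from $\R^J$ to $V$ satisfies $AA^*\geq c_1^2$ for a constant $c_1>0$. Let the $\zeta_j$ be independent and uniform on $[0,1]$, and put $U:=\sum_j\zeta_j1_{D_j}$.

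Let $W'$ be standard Gaussian in $\R^J$ and $t:=\sqrt\eta/c_1$. Then $tAW'$ is distributed as $\sqrt\eta\,W$ plus an independent Gaussian vector, so $h(L+\sqrt\eta\,W)\leq h(L+A(\theta\zeta+tW'))$. The right-hand side exceeds $h(L+\theta A\zeta)$ by the mutual information between $W'$ and $L+A(\theta\zeta+tW')$. This is at most the mutual information between $W'$ and $\theta\zeta+tW'$, which equals $J\,h(\zeta_1+(t/\theta)W_1')$. The last entropy tends to $h(\zeta_1)=0$ as $t/\theta\to0$.
\end{proof}

Taking $L=0$ and $\theta=\eta=1$ gives $h(\Pi U)\geq-CN$, so $h(\G)\geq-CN$ by \eqref{gibbs}. The reverse bound follows from $\E\|\Pi\mu\|_2^2\leq CN$. Thus
\begin{equation}\label{hbound}
|h(\G)|\leq CN .
\end{equation}

\section{A Transport Inequality}\label{sec_transport}

\begin{prop}\label{prop_transport}
For every window $\phi$ and every $\e>0$ there is $\delta>0$ such that for all large $n$ the following holds. If $H(\nu|\G)\leq\delta N$, then there is a coupling $(L,L')$ of $\G$ and $\nu$ with
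\[
\E\|T_\phi(L-L')\|_1\leq\e N .
\]
\end{prop}
\begin{proof}
We may assume $\check\phi\geq0$, because every window is a difference of two such windows. Indeed, let $g(v):=\sup_{|w-v|\leq1}|\check\phi(w)|$, and let $\phi_0$ be a window with $\check\phi_0\geq0$ and $\int_{|v|\leq1}\check\phi_0\geq1$. Then $g*\check\phi_0$ dominates $|\check\phi|$, and its Fourier transform is a window. The coupling below does not depend on $\phi$.

\medskip
\textbf{Step 1: The Brenier map is nearly a translation.}
Let $L\sim\G$ and write $\E_\nu\la\cdot,1\ra=\alpha N$. The entropy inequality for the $\mathrm{Gamma}(N)$ variable $\la L,1\ra$ gives $\alpha-1-\log\alpha\leq\delta$, so $|\alpha-1|\leq C\sqrt\delta$ for $\delta\leq1$. By \cite{McC95,McC97}, the gradient $\Theta_0$ of a convex function pushes $\G$ to $\nu$, and its Alexandrov derivative $A$ satisfies the change of variables formula almost everywhere. Taking logarithms in this formula gives
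\[
\E\log\det A(L)=(\alpha-1)N-H(\nu|\G).
\]
We smooth the map by setting $\Theta(L):=\int\Theta_0(L+y)g_0(y)\,dy$, where $g_0$ is a smooth probability density with compact support in the interior of $\K$. Then $\Theta$ is smooth near $\K$, maps $\K$ into $\K$, and has symmetric derivative $D\Theta(L)\geq\int A(L+y)g_0(y)\,dy$. Keep $n$ fixed and let the support of $g_0$ shrink to $0$. Translations by elements of $\K$ act continuously on $L^1(\G)$, so $\Theta\to\Theta_0$ in $L^1(\G)$. By the concavity of $\log\det$ we also have $\liminf\E\log\det D\Theta\geq\E\log\det A$.

For $t>0$ the map $L\mapsto L+t\Theta(L)$ is injective and sends $\K$ into $\K$. Hence
\[
\E\big[\det(I+tD\Theta)\,e^{-t\la\Theta,1\ra}\big]\leq1 .
\]
Jensen's inequality and $t\downarrow0$ yield $\E\tr D\Theta\leq\E\la\Theta,1\ra$. We may therefore fix $g_0$ such that $\E\|T_\phi(\Theta-\Theta_0)\|_1\leq1$, $|\E\la\Theta,1\ra-\alpha N|\leq1$ and
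\[
\E\big[\tr D\Theta-N-\log\det D\Theta\big]\leq2\delta N .
\]
If $f=\lambda-1-\log\lambda$, then $|\lambda-1|\leq\sqrt{2f}+2f$. Applying this to the eigenvalues of $D\Theta$, we see that $X:=\Theta-\mathrm{id}$ satisfies, in the trace norm,
\begin{equation}\label{trace}
\E\|DX(L)\|_{\tr}\leq C\sqrt\delta\,N .
\end{equation}

\medskip
\textbf{Step 2: Making holes.}
Let $L=\Pi\mu$ as in Lemma \ref{lem_param}, and put
\[
u(L,x):=T_\phi X(L)(x)=\la X(L),K_\phi(x,\cdot)\ra .
\]
Fix $R\geq1$, $\theta\in(0,1)$ and $q\geq1$. Let $\mu_x$ be the restriction of $\mu$ to $B(x,R)$, and let $\mathcal A_x$ be the event that $\mu_x$ has at most $q$ atoms, counted with multiplicity, and mass at most $q$. Lemma \ref{lem_mass} gives $\P(\mathcal A_x^c)\leq CR^d/q$, since the number of atoms and the mass have the same mean.

Put $L_{x,t}:=\Pi(\mu-(1-t)\mu_x)$ for $t\in[\theta,1]$. Multiplying at most $q$ exponential variables by $t$ multiplies their joint density by at most $\theta^{-q}$, and it preserves $\mathcal A_x$. Hence for every functional $\Psi\geq0$
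\begin{equation}\label{change}
\E\big[1_{\mathcal A_x}\Psi(\mu-(1-t)\mu_x)\big]\leq\theta^{-q}\,\E\big[1_{\mathcal A_x}\Psi(\mu)\big].
\end{equation}
On $\mathcal A_x$ we estimate the negative part of $u$ by
\begin{equation}\label{three}
u(L,x)_-\leq|u(L,x)-u(L_{x,\theta},x)|+\big(T_\phi\Theta(L_{x,\theta})(x)\big)_-+|T_\phi L_{x,\theta}(x)| .
\end{equation}

For the first term we differentiate in $t$ and apply \eqref{change}. Its expectation on $\mathcal A_x$ is at most
\[
\theta^{-q-1}\,\E\big[1_{\mathcal A_x}|\la DX(L)\Pi\mu_x,K_\phi(x,\cdot)\ra|\big].
\]
For every unit vector $v\in V$, (K2) and the Cauchy-Schwarz inequality give
\[
\int1_{\mathcal A_x}\,|\la v,\Pi\mu_x\ra|\,|T_\phi v(x)|\,dx\leq C_Rq .
\]
Diagonalizing $DX(L)$ and using \eqref{trace}, we find that the first term contributes at most $C_Rq\theta^{-q-1}\sqrt\delta N$ after integration over $x$.

Since $\Theta(L)\in\K$, (K3) gives $\E\int(T_\phi\Theta(L))_-\,dx=o(N)$. By \eqref{change}, the second term in \eqref{three} contributes $\theta^{-q}o(N)$. By \eqref{decay}, the third term contributes at most $C(\theta+1/R)N$.

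On $\mathcal A_x^c$ we use $u_-\leq(T_\phi\Theta(L))_-+|T_\phi L|$. By tameness this contributes at most $o(N)+C(R^d/q)^{1/2}N$.

Choosing first $R$ and $\theta$, then $q$, and then $\delta$, we obtain $\E\int u_-\,dx\leq\e N/4$ for large $n$. On the other hand,
\[
\E\int u\,dx=\phi(0)\,\E\la X,1\ra\leq C(\sqrt\delta N+1).
\]
As $|u|=u+2u_-$, the coupling $(L,\Theta_0(L))$ has the required property if $\delta$ is small enough.
\end{proof}

\section{Approximation by Independent Blocks}\label{sec_blocks}

Let $F$ be a square integrable random element of a separable Hilbert space. We denote by $I_\eta(F)$ the mutual information between $F$ and the sum of $F$ and an independent white noise of variance $\eta$. We use the following properties, see \cite{CT} for the first two.
\begin{enumerate}
\item[(I1)] $I_\eta(F)$ does not increase under linear contractions and is concave in the law of $F$. It is subadditive over orthogonal components, and additive if these are independent.
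\item[(I2)] $I_\eta(F)\leq\E\|F\|^2/2\eta$. If $F$ lies in a fixed subspace of dimension $m$, then $I_\eta(F)\leq\frac m2\log(1+\E\|F\|^2/m\eta)$. For $F\in V$ we have $h(F+\sqrt\eta\,W)=I_\eta(F)+\frac N2\log(2\pi e\eta)$.
\item[(I3)] $I_\eta(F+F')^{1/2}\leq I_\eta(F)^{1/2}+I_\eta(F')^{1/2}$, whatever the dependence between $F$ and $F'$.
\end{enumerate}
To see (I3), split the noise into two independent parts. This gives $I_\eta(F+F')\leq I_{t\eta}(F)+I_{(1-t)\eta}(F')$ for $0<t<1$. As $I_\eta$ is concave in $1/\eta$ \citep{GSV}, we have $I_{t\eta}\leq I_\eta/t$, and it remains to optimize over $t$.

Fix $R\geq1$ and let $Q:=[0,R)^d$. Cover all but a small part of $E$ by disjoint small coordinate patches, away from the singular set, on which the metric is almost Euclidean and $\tau$ is almost the coordinate frame. Fill the patches with lattices of cubes, and let the patches shrink slowly as $n\to\infty$. This produces charts $\kappa_1,\dots,\kappa_B$, defined on balls in $\R^d$ whose radius tends to infinity, with the following properties. The \emph{blocks} $\kappa_b(Q)$ are disjoint, $BR^d=(1+o(1))N$, the charts are $(1+o(1))$-bi-Lipschitz, and
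\[
\dist\big(\kappa_b(u+v),\exp_x\tau_xv\big)\to0,\qquad x=\kappa_b(u),
\]
uniformly in $b$ and in bounded $u,v$. Let $\U:\bigoplus_bL^2(Q)\to L^2(E)$ be the linear isometry that moves the $b$-th component to the $b$-th block and corrects for the Jacobian, which is $1+o(1)$.

\begin{lemma}\label{lem_glue}
Let $\mu$ and $\mu_1,\dots,\mu_B$ be tame random measures on $E$ and on $\R^d$, respectively, such that the restriction of $\mu$ to $\kappa_b(Q)$ is the image of $\mu_b|_Q$. For a multiplier $\psi$, $r\geq0$, $u\in Q$ and $x=\kappa_b(u)$,
\begin{gather}
\E\sup_{|v|\leq r}\big|T_\psi\mu(\exp_x\tau_xv)-\check\psi*\mu_b(u+v)\big|^2\leq C_r(1+\dist(u,\partial Q))^{-2}+o(1),\label{glue1}\\
\E\big\|T_\psi\mu-\U(\check\psi*\mu_b)_b\big\|_2^2\leq(C/R+o(1))N .\label{glue2}
\end{gather}
The constants do not depend on $R$. For fixed $R$, the terms $o(1)$ are uniform over measures with a given tameness bound.
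\end{lemma}
\begin{proof}
By \eqref{decay} and \eqref{conv}, the contributions of the mass inside the block differ by $o(1)\mu_b(Q)$. The mass outside the block has distance at least $\frac12\dist(u,\partial Q)$ from $x$, respectively from $u$, so its contribution is controlled by \eqref{decay} and tameness. This proves \eqref{glue1}. Integration gives \eqref{glue2}, since the blocks cover all but $o(N)$ of the measure $dx$.
\end{proof}

Let $\lambda$ be the law of a tame random measure $\mu_*$ on $Q$. Given $\eta>0$ and a window $\psi$, put
\[
\J(\lambda):=\tfrac12\log(2\pi e\eta)+R^{-d}I_\eta\big((\check\psi*\mu_*)|_Q\big).
\]
This quantity does not involve the model. Let $\mu^\lambda$ be the measure on $E$ obtained by placing independent copies of $\mu_*$ in the blocks, and let $\nu^\lambda$ be the law of $\Pi(\mu^\lambda+\e U)$, with an independent $U$ from Lemma \ref{lem_noise}.

\begin{prop}\label{prop_entropy}
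Fix two models with band $\Omega$, a tameness bound and $\e>0$. There are $\eta>0$, a window $\psi$ and $R_0$ such that for $R\geq R_0$ and large $n$ the following holds in both models.
\begin{enumerate}
\item Let $\mu$ be a random measure with $\Pi\mu\sim\G$, and let $\lambda$ be the law of its pull-back from a uniformly chosen block. Then $h(\G)/N\leq\J(\lambda)+\e$.
\item For every $\lambda$ obeying the tameness bound, $h(\nu^\lambda)/N\geq\J(\lambda)-\e$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose $\eta$ with $\omega(\sqrt\eta/\e)\leq\e/2$. Let $0\leq\psi\leq1$ be a window equal to $1$ on $(1-\delta)\Omega$.

(1) We have $h(\G)\leq h(\Pi\mu+\sqrt\eta\,W)=\frac N2\log(2\pi e\eta)+I_\eta(\Pi\mu)$, and $I_\eta(\Pi\mu)\leq CN/\eta$ by tameness. The vector $\Pi\mu-T_\psi\mu$ lies in a subspace of dimension at most $C\delta N$ and has norm at most $\|\Pi\mu\|_2$. By (I2) its information is at most $C\delta\log(1+1/\delta\eta)N$, which is an arbitrarily small multiple of $N$ if $\delta$ is small. Fix such a $\delta$.

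Let $\mu_b$ be the pull-back of $\mu$ from the $b$-th block, extended by zero. By \eqref{glue2} and (I2), the information of $T_\psi\mu-\U(\check\psi*\mu_b)_b$ is an arbitrarily small multiple of $N$ if $R$ is large. Now (I3) and (I1) give
\[
I_\eta(\Pi\mu)\leq\sum_bI_\eta\big((\check\psi*\mu_b)|_Q\big)+\frac\e2N\leq B\,I_\eta\big((\check\psi*\mu_*)|_Q\big)+\frac\e2N ,
\]
where the last step is concavity. As $BR^d\sim N$, this proves (1).

(2) Since $T_\psi=T_\psi\Pi$ is a contraction, $I_\eta(\Pi\mu^\lambda)\geq I_\eta(T_\psi\mu^\lambda)$. By \eqref{glue2}, (I3) and the independence of the blocks, the right-hand side is at least $B\,I_\eta((\check\psi*\mu_*)|_Q)-\e N/4$ for large $R$. Now apply (I2) and Lemma \ref{lem_noise}.
\end{proof}

Suppose that $\lambda$ has mean total mass at most $(1+o(1))R^d$. Then \eqref{gibbs} and part (2) give
\begin{equation}\label{compare}
0\leq H(\nu^\lambda|\G)/N\leq h(\G)/N-\J(\lambda)+2\e+o(1).
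\end{equation}
The law in part (1) is of this kind, and by Lemma \ref{lem_mass} its tameness bound depends only on the model. Take it from the first model at level $n$, and apply \eqref{compare} in the second model at level $n'$. We obtain $h(\G)/N\leq h(\G')/N'+4\e$ for all large $n$ and $n'$. The two models may be interchanged or taken equal. In view of \eqref{hbound} we have proved

\begin{cor}\label{cor_s}
The limit $s:=\lim_nh(\G)/N$ exists, is finite and depends only on $\Omega$.
\end{cor}

We can now define $\Xi$. Consider model (B) with trivial $\Gamma$ and lift the measure $\mu$ of Lemma \ref{lem_param} to a periodic measure on $\R^d$. Applying an independent uniform translation and an independent Haar distributed element of $\Or$, we get a random measure $\Xi_n$. It is stationary, $\Or$-invariant and tame, and its intensity tends to one. \emph{We let $\Xi$ be any subsequential limit in distribution of $\Xi_n$ in the vague topology.} It is stationary, $\Or$-invariant and tame, and has intensity one.

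In an arbitrary model with band $\Omega$, let $\Xi_1,\dots,\Xi_B$ now denote independent copies of $\Xi$, and let $\mu^\Xi$ be the measure on $E$ obtained by placing $\Xi_b|_Q$ in the $b$-th block.

\begin{prop}\label{prop_coupling}
Let $\phi$ be a window and $\e>0$. For all sufficiently large $R$ and then all large $n$, one can couple $L\sim\G$ with $\Xi_1,\dots,\Xi_B$ so that $\E\|T_\phi L-T_\phi\mu^\Xi\|_1\leq\e N$.
\end{prop}
\begin{proof}
Apply Proposition \ref{prop_entropy} with a small $\e'$ to the torus and the given model. On the torus we use part (1) for the uniformly translated measure and for the blocks obtained from a lattice of cubes rotated by an element of $\Or$. The error terms are uniform in this element. Averaging over $\Or$ and using concavity shows that the law of $\Xi_n|_Q$ has $\J\geq s-\e'-o(1)$.

Along the chosen subsequence, $(\check\psi*(\Xi_n|_Q))|_Q$ converges in distribution in $L^2(Q)$, because $\Xi(\partial Q)=0$ almost surely. It has bounded fourth moments, so it converges in the quadratic Wasserstein distance. By (I2) and (I3), the law $\lambda$ of $\Xi|_Q$ therefore satisfies $\J(\lambda)\geq s-\e'$.

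Now \eqref{compare} gives $H(\nu^\lambda|\G)\leq4\e'N$ in the given model for large $n$. The claim follows from Proposition \ref{prop_transport} and $\|T_\phi(\e'U)\|_1\leq C\e'N$.
\end{proof}

\section{Removing the Constraint}\label{sec_constraints}

We first show that the points of Lemma \ref{lem_param} stay equidistributed under exponential tilts.

\begin{lemma}\label{lem_tilt}
For every $g\in C(E)$ we have $N^{-1}\log\E\exp\sum_ig(x_i)\to\int g\,d\sigma$. In particular, for strictly positive $p\in\bigcup_nV_n$,
\begin{equation}\label{Zp}
N^{-1}\log Z(p)\to s-1-\int\log p\,d\sigma .
\end{equation}
\end{lemma}
\begin{proof}
Fix such a $p$ and consider the operator $A:=\Pi p^{-2}\Pi$ on $V$. By (K1), $\Pi$ is approximated by operators $T_\psi$ up to an arbitrarily small multiple of $\sqrt N$ in Hilbert-Schmidt norm. So (K4) gives $\|[\Pi,p^{-2}]\|_{HS}^2=o(N)$. Hence for every integer $m\geq1$
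\[
\tr A^m=\tr(p^{-2m}\Pi)+o(N)=N\int p^{-2m}d\sigma+o(N),
\]
and therefore $\log\det A=-2N\int\log p\,d\sigma+o(N)$.

Let $L=\Pi\mu'\sim\G_p$ with $\mu'\geq0$. Then
\[
\la A^{-1}L,L\ra=\sup_{v\in V}\big(2\la T_\chi\mu',v\ra-\|v/p\|_2^2\big)\leq\|p\,T_\chi\mu'\|_2^2 .
\]
We have $p(x)/p(y)\leq1+C_p\dist(x,y)/n$. So by \eqref{tail} and \eqref{decay}, the right-hand side has mean at most $C_0N$ for large $n$, where $C_0$ \emph{does not depend on $p$}. Comparing $\G_p$ with the Gaussian law of covariance $A$ gives $h(\G_p)\leq\frac12\log\det(2\pi A)+C_0N/2$. Together with \eqref{hbound} and $\log\E\prod_ip(x_i)^{-1}=h(\G_p)-h(\G)$, this yields
\[
\limsup_n N^{-1}\log\E\exp\sum_ig(x_i)\leq\int g\,d\sigma+C_1
\]
for $g=-\log p$, with $C_1$ independent of $p$. Such $g$ are dense in $C(E)$, so the bound holds for all continuous $g$. Applying it to $tg$ with $t>1$ and using Jensen's inequality replaces $C_1$ by $C_1/t$, so we may take $C_1=0$. The lower bound follows from the upper bound for $-g$, since $\E e^Y\,\E e^{-Y}\geq1$ for every random variable $Y$.
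\end{proof}

Next we record the properties of $S$. They are well known in maximum entropy spectral estimation, see \cite{RKL}. Let $\K_\F$ be the cone of functionals on $\F$ given by positive measures. It is dual to the cone of nonnegative functions in $\F$, and admissibility says that $c$ lies in its interior. The function \eqref{dual} is thus coercive. It is also lower semicontinuous and strictly convex, so it has a unique minimizer $S$.

Varying $S$ by a positive factor gives $c(S)=1$. Adding a small multiple of a nonnegative $f\in\F$ gives $\int f/S\,d\sigma\leq c(f)$. So $c-\sigma/S$ lies in $\K_\F$ and vanishes at $S$, which means that it is represented by a measure on $\{S=0\}$. If $\mu$ satisfies $\C$ and its absolutely continuous part has density $f$, then $\int\log(Sf)\,d\sigma\leq\log c(S)=0$. This proves the statements about $H(\sigma|\mu)$ made in Section \ref{sec_results}.

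Define $\pi:V\to\F^*$ by $\pi L(f):=\la L,f\ra/N$, and let $\mathsf w(a)$ be the $(N-1-k)$-dimensional volume of $\K\cap\pi^{-1}(a)$. The vector
\[
L^\C:=\sum_{j<N}m_j^{(n)}e_j
\]
is uniformly distributed on $\K\cap\pi^{-1}(c)$, and $F_n=T_\psi L^\C$. Moreover,
\begin{equation}\label{wvol}
\mathsf w(c)=N^{(N-1-k)/2}\vol_{N-1-k}\M_n^\C(E).
\end{equation}

\begin{prop}\label{prop_constraint}\strut
\begin{enumerate}
\item $N^{-1}\log\mathsf w(c)\to s-\int\log S\,d\sigma$.
\item Let $\delta\in(0,1)$ and let $n$ be large. On the probability space of Lemma \ref{lem_param} there are a law $\Q$ with $\E(d\Q/d\P)^2\leq e^{5\delta N}$ and a random vector that under $\Q$ is distributed as $L^\C$, such that for every window $\phi$ and every $r\geq0$, $\Q$-almost surely,
\begin{equation}\label{close}
\int\sup_{\dist(z,x)\leq r}\big|S(x)\,T_\phi L^\C(z)-T_\phi\mu(z)\big|\,dx\leq C\delta N .
\end{equation}
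The constant depends on $\phi$ and $r$ but not on $\delta$.
\item If $S>0$, then every random measure $\mu'\geq0$ with $\Pi\mu'=L^\C$ is tame.
\end{enumerate}
\end{prop}
\begin{proof}
Put $p:=S+\delta$, so that $c(p)=1+\delta$. Under $\G_p$, the vector $\pi L$ has density $e^{o(N)}\mathsf w(a)e^{-Na(p)}/Z(p)$, where the first factor does not depend on $a$. Its Laplace transform at $Nf$ is $Z(p+f)/Z(p)$. By \eqref{Zp} and the differentiability of the limit at $f=0$, we get $\pi L\to\sigma/p$ in probability.

The functional $c-\sigma/p$ is the sum of $c-\sigma/S\in\K_\F$ and of a measure with positive density. Hence it lies in the interior of $\K_\F$. Choose a bounded neighborhood $\mathcal O$ of $\sigma/p$ on which $c-a\in\K_\F$ and $a(p)\geq1-\delta$. Translation by an element of $\K$ preserves $\K$, so $\mathsf w(a)\leq\mathsf w(c)$ for $a\in\mathcal O$. Since $\G_p(\pi L\in\mathcal O)\to1$, we obtain
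\begin{equation}\label{wlow}
\mathsf w(c)\geq Z(p)\,e^{(1-\delta)N-o(N)} .
\end{equation}
Next, fix points $y_0,\dots,y_k\in E$ at which the evaluations on $\F$ are linearly independent, and thicken the section to
\[
\mathcal B:=\Big\{L+\sum_{i=0}^kt_i\Pi\delta_{y_i}:\ L\in\K\cap\pi^{-1}(c),\ t\in[0,1]^{k+1}\Big\}.
\]
This set has volume $e^{o(N)}\mathsf w(c)$, and $\la\cdot,p\ra=(1+\delta)N+O(1)$ on it. Therefore
\begin{equation}\label{wup}
1\geq\G_p(\mathcal B)=\mathsf w(c)\,Z(p)^{-1}e^{-(1+\delta)N+o(N)}\geq e^{-2\delta N-o(N)} .
\end{equation}
Part (1) follows from \eqref{wlow}, \eqref{wup} and \eqref{Zp} on letting $\delta\to0$.

For (2), let $\Q$ be $\P_p$ conditioned on $\Pi(\mu/p)\in\mathcal B$. By Lemma \ref{lem_tilt} we have $\E(d\P_p/d\P)^2=e^{o(N)}$, so \eqref{wup} gives the bound on $d\Q/d\P$. On $\mathcal B$ the density of $\G_p$ depends only on $t$. Hence under $\Q$
\[
\Pi(\mu/p)=L^\C+\sum_it_i\Pi\delta_{y_i}
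\]
with $L^\C$ exactly uniform on the section. In particular, $\mu/p$ has mass at most $N+k+1$. Now \eqref{close} follows from \eqref{decay} and $|S(x)-p(y)|\leq\delta+C\dist(x,y)/n$.

For (3), note that $N^{-1}\log\mathsf w$ is concave by the Brunn-Minkowski inequality. By (1) and homogeneity, it converges on the interior of $\K_\F$ to
\[
a\mapsto s-1+\min_{f\in\F,\,f\geq0}\Big(a(f)-\int\log f\,d\sigma\Big).
\]
As the minimizer is unique, this function is differentiable at $c$ with gradient $S$. So any supergradients $p_n\in\F$ of $N^{-1}\log\mathsf w$ at $c$ converge to $S$ \cite[Theorem 24.5]{Roc}. By Lemma \ref{lem_mass}, for large $n$,
\[
\P\big(\mu'(B(x,r_0))\geq t\big)\leq\frac{\mathsf w(c-t\,\pi\Pi\beta_x)}{\mathsf w(c)}\leq e^{-t\la\beta_x,p_n\ra}\leq e^{-t\min S/3}.\qedhere
\]
\end{proof}

\section{Proofs of the Main Results}\label{sec_proofs}

\begin{proof}[Proof of Theorem \ref{thm_vol}]
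Combine \eqref{wvol} with Proposition \ref{prop_constraint}(1) and put $v_\Omega:=e^s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_local}]
For $L\in V$ put
\[
\Phi(L):=\int G\big(x,T_\psi L(\exp_x\tau_x\,\cdot\,)\big)\,d\sigma(x),\qquad\ell:=\int\E\,G(x,\check\psi*\Xi)\,d\sigma(x).
\]
By (K2),
\begin{equation}\label{lip}
|\Phi(L)-\Phi(L')|\leq CN^{-1}\|T_\psi(L-L')\|_1 .
\end{equation}
By \eqref{glue1} and the stationarity of $\Xi$, we have $|\E\Phi(\Pi\mu^\Xi)-\ell|\leq CR^{-1/2}+o(1)$. Proposition \ref{prop_coupling} and \eqref{lip} then show $\E_\G\Phi\to\ell$.

Suppose that the event $\{\Phi>\ell+\e/2\}$ has $\G$-probability at least $e^{-\delta N}$. Conditioning on it gives a law $\nu$ with $H(\nu|\G)\leq\delta N$ and $\E_\nu\Phi\geq\ell+\e/2$. For small $\delta$ and large $n$ this contradicts Proposition \ref{prop_transport} and \eqref{lip}. The lower tail is treated in the same way. So there is $a_0>0$ with $\G(|\Phi-\ell|>\e/2)\leq e^{-a_0N}$ for large $n$.

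Now take $\Q$ from Proposition \ref{prop_constraint}, with $\delta$ so small that $5\delta\leq a_0/2$ and that, by \eqref{close}, the integral of $G(x,S(x)F_{n,x})$ differs from $\Phi(\Pi\mu)$ by at most $\e/2$. By the Cauchy-Schwarz inequality, the probability in the theorem is at most
\[
\Q\big(|\Phi(\Pi\mu)-\ell|>\e/2\big)\leq e^{5\delta N/2}e^{-a_0N/2}\leq e^{-a_0N/4}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_clt}]
\textbf{Step 1: Approximation in $L^2$.}
Let $\delta>0$, let $\phi$ be a window with $\phi(0)=1$, and put
\[
Y:=\U\big((\check\phi*\Xi_b-1)|_Q\big)_b .
\]
This field is centered, with independent blocks. We claim that for all large $R$ and then all large $n$ there is a coupling with
\begin{equation}\label{L2}
\E\|S\,T_\phi L^\C-1-Y\|_2^2\leq\delta N .
\end{equation}
Indeed, apply Proposition \ref{prop_constraint}(2) with a small $\delta'$. The law of $\Pi\mu$ under $\Q$ has relative entropy at most $5\delta'N$ with respect to $\G$. So \eqref{close}, Propositions \ref{prop_transport} and \ref{prop_coupling}, and \eqref{glue2} give a coupling in which the expected $L^1$ norm of the difference is an arbitrarily small multiple of $N$. By Proposition \ref{prop_constraint}(3), the difference has pointwise bounded fourth moments, with a bound independent of $R$ and $\delta'$. H\"older's inequality yields \eqref{L2}. The same argument proves \eqref{L2} with $T_\phi L$, $L\sim\G$, in place of $S\,T_\phi L^\C$.

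\medskip
\textbf{Step 2: The spectral density.}
The spectral measure $\varrho$ of $\Xi$ is $\Or$-invariant and normalized by $\operatorname{Var}(\check\psi*\Xi(0))=(2\pi)^{-d}\int\psi^2d\varrho$. On the torus, along the subsequence defining $\Xi$, tameness gives for $L\sim\G$ and every window $\psi$
\[
(2\pi)^{-d}\int\psi^2d\varrho=\lim N^{-1}\E\|T_\psi(L-1)\|_2^2 .
\]
For $|\psi|\leq1$ the right-hand side is bounded by a constant, so $\varrho$ is finite on the interior of $\Omega$. Conditioning on the points in Lemma \ref{lem_param} gives
\[
\E\|T_\psi(L-1)\|_2^2\geq\E\sum_i\|K_\psi(\cdot,x_i)\|_2^2=\tr T_{\psi^2},
\]
so $\int\psi^2d\varrho\geq\int\psi^2d\xi$.

Let $|\psi|\leq1$ be supported in the set where $\phi=1$. The covariance operator of $Y$ has norm at most $CR^d$. Hence \eqref{L2} and (K1) give
\[
\int\psi^2d\varrho\leq2(2\pi)^d\delta+CR^d\int\psi^2d\xi .
\]
Thus every invariant compact null set in the interior of $\{\phi=1\}$ has $\varrho$-measure at most $2(2\pi)^d\delta$. As $\delta$ and $\phi$ are arbitrary, $\varrho$ is absolutely continuous on the interior of $\Omega$, and its density $\rho$ is at least $1$.

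\medskip
\textbf{Step 3: Gaussian fluctuations.}
Let $\delta$ be small, and let $0\leq\phi\leq1$ be a window equal to $1$ on $(1-\delta)\Omega$. Choose a window $\varsigma\geq0$ with $\|\varsigma^2-\phi^2\rho\|_1\leq\delta$. Then $\|\varsigma^2-\rho\|_{L^1(\Omega)}\leq\e$ if $\delta$ is small enough.

For an even integrable function $g$, let $A(g)$ be the operator on $L^2(Q)$ with kernel $\check g(u-v)$, and put $\Sigma(g):=\U(\bigoplus_bA(g))\U^*$. The covariance operator of $Y$ is
\[
\Sigma(\phi^2\rho)=T_{\varsigma^2}+\Sigma_1+\Sigma_2,\qquad\Sigma_1:=\Sigma(\phi^2\rho-\varsigma^2),\quad\Sigma_2:=\Sigma(\varsigma^2)-T_{\varsigma^2}.
\]
The positive operator $\Sigma':=\Sigma(|\phi^2\rho-\varsigma^2|)$ has trace at most $\delta N$ for large $n$, and $\la\Sigma_1f,f'\ra^2\leq\la\Sigma'f,f\ra\la\Sigma'f',f'\ra$ for all $f,f'$. By \eqref{decay} and \eqref{conv}, $\|\Sigma_2\|_{HS}^2\leq(C/R+o(1))N$. We take $R$ so large that this is at most $\delta N$ and that \eqref{L2} holds.

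Put $g_j:=e_j/(\sqrt NS)$. This is an orthonormal system multiplied by the bounded function $1/S$. For $\xi_j\in(1-\delta)n\Omega$ we have
\[
\sqrt N\,m_j^{(n)}=\la S\,T_\phi L^\C,g_j\ra=\la1,g_j\ra+\la Y,g_j\ra+Z_j ,
\]
where $\sum_j\E Z_j^2\leq C\delta N$ by \eqref{L2}. Let $I_n$ consist of those $j\geq1$ with $\xi_j\in(1-\delta)n\Omega$ for which each of
\[
\E Z_j^2,\qquad\la1,g_j\ra^2,\qquad\la\Sigma'g_j,g_j\ra,\qquad\|\Sigma_2g_j\|_2^2
\]
is at most $\sqrt\delta$. The second quantity equals $N(\int e_j/S\,d\sigma)^2$. Since $1/S\in L^2(\sigma)$, it exceeds $\sqrt\delta$ for only $o(N)$ indices. Each of the other three has sum at most $C\delta N$. Thus $|I_n|\geq(1-C\sqrt\delta)N$. Here and below, the constants in front of powers of $\delta$ do not depend on $\phi$, $\varsigma$ or $R$.

For $i,j\in I_n$, the covariance of $\la Y,g_i\ra$ and $\la Y,g_j\ra$ differs by at most $C\delta^{1/4}$ from $\la T_\varsigma g_i,T_\varsigma g_j\ra$. By (K4),
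\[
\la T_\varsigma g_i,T_\varsigma g_j\ra=\varsigma(\xi_i/n)\,\varsigma(\xi_j/n)\int\frac{e_ie_j}{S^2}\,d\sigma+O(1/n).
\]
Finally, $\la Y,g_j\ra$ is a sum of independent centered variables, one for each block. The sum of their fourth moments is at most
\[
C_R\sum_b\Big(\int_{\kappa_b(Q)}g_j^2\,dx\Big)^2\leq C_R\|g_j\|_\infty^2\leq C_R/n .
\]
The last step uses $\|e_j\|_\infty^2\leq Cn^{d-1}$ for $j<N$, which is due to \cite{Hor} in case (A) and trivial in case (B). By Lyapunov's central limit theorem, the distance of $(\la Y,g_{j_1}\ra,\dots,\la Y,g_{j_l}\ra)$ to the centered normal law with the same covariance tends to zero, uniformly in the indices. The theorem follows if $\delta$ is small in terms of $\e$ and $l$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_sine}]
By universality it suffices to consider the circle without constraints, with $\pi n=m\in\mathbb N$ and $N=2m+1$. The map from the Verblunsky coefficients $\alpha_0,\dots,\alpha_{m-1}$ to the first $m$ complex moments is triangular, with Jacobian $\prod_j(1-|\alpha_j|^2)^{2(m-j)-2}$. Integrating and passing to orthonormal coordinates gives $\vol\M_n=(2\pi)^m/(2m-1)!!$. By Stirling's formula, $v_\Omega=\sqrt{2\pi e}$.

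Now take the circular ensemble with $\beta=4$ and $m+1$ points, and give the points independent $\mathrm{Dirichlet}(2,\dots,2)$ weights. By \cite{KN}, the coefficients $\alpha_0,\dots,\alpha_{m-1}$ of this measure are independent, with densities proportional to $(1-|\alpha_j|^2)^{2(m-j)-1}$. So the density of its moment vector with respect to the uniform distribution is at most $\prod_{i=1}^m\frac{2i}{2i-1}\leq C\sqrt m$. Theorem \ref{thm_local} therefore applies to it, and by rotation invariance its blow-up at a fixed point converges to $\check\psi*\Xi$.

On the other hand, the rescaled points converge to the $\mathrm{Sine}_4$ process of intensity $\frac12$, and the weights multiplied by $N$ converge to independent $\mathrm{Gamma}(2)$ variables. This identifies the fields $\check\psi*\Xi$. For $|t|<1$ the form factor of $\mathrm{Sine}_4$ is $K_4(t)=\frac{|t|}2-\frac{|t|}4\log(1-|t|)$, see \cite{Mehta}. The weights have mean $2$ and variance $2$, so $\rho(\pi t)=\frac12(2+4K_4(t))$.
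\end{proof}

\end{document}
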